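\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ha}{Ha}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CH}{CH}

\title{Partial Hasse invariants and flops of unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine the birational geometry of the automorphic line bundles on the special fibre of a compact unitary Shimura variety of any signature, at a good prime which is inert in the totally real field. Up to Frobenius, the Shimura varieties with permuted signatures are isomorphic in codimension one, and their nef cones are the Mori chambers. For every scalar weight we deduce the powers of the partial Hasse invariants which divide all mod $p$ automorphic forms, the asymptotic dimension of the space of forms, and the proportion which lifts to characteristic zero. We also decide when the ring of these forms is finitely generated.
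\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Chronology}

Dividing a modular form modulo $p$ by the Hasse invariant as often as possible leads to the filtration of Serre and Swinnerton-Dyer. Hilbert modular forms have one partial Hasse invariant for each embedding, and Andreatta and Goren \cite{AG} asked which weights are reached by dividing. Diamond and Kassaei \cite{DK} proved that a form divisible by none of them has its weight in the cone $pk_\tau\geq k_{\sigma^{-1}\tau}$. The same inequalities define the nef cone, as was conjectured by Tian and Xiao \cite{TX} and proved by Yang \cite{Y1}. So every Hilbert modular form modulo $p$ is a monomial in the Hasse invariants times a form of nef weight.

For unitary groups of higher rank, $\mu$-ordinary Hasse invariants were constructed by Goldring and Nicole \cite{GN}. Hernandez \cite{Her} gave a local construction of partial invariants $\Ha_\tau$. He showed that they are reduced when the signatures are distinct, and that they factor when two signatures agree. Goldring and Koskivirta conjectured that invariants of this kind govern the cone of all weights \cite{GK1}, and proved divisibility theorems for some groups of small rank \cite{GK2}. Yang \cite{Y2} found the nef cone in every signature, when $p$ splits in the CM extension.

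This article describes what happens outside the nef cone. The picture of Diamond and Kassaei changes as soon as two signatures differ. There are then forms divisible by no Hasse invariant whose weight is not nef. They come from forms of nef weight on \emph{other} Shimura varieties, and this accounts for all of them in the interior of the cone of weights.

\subsection{Results}

Let $L$ be a CM field and $L^+$ its totally real subfield, of degree $f$. Let $p$ be inert in $L^+$ and unramified in $L$. We speak of the \emph{split} or the \emph{inert} case according to its behaviour in $L/L^+$. Put $\kappa=\overline{\mathbb F}_p$, fix $\tau_0:\mathcal O_L\to\kappa$, and let $\tau_t=\sigma^t\tau_0$ for $t\in\ZZ$. A \emph{signature} of rank $h$ is a map $q:\ZZ\to\{0,\dots,h\}$ with $q_{t+f}=q_t$ in the split case and $q_{t+f}=h-q_t$ in the inert case.

We fix the data away from $p$ and $\infty$, and write $S_q$ for the special fibre, over $\kappa$, of the unitary Shimura variety of signature $q$ and hyperspecial level. We assume it is compact, in the sense of hypothesis (P) of Section \ref{s2}. This includes the varieties of \cite[\S9]{Her}. Let $X$ be a connected component and put
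\[ J=\{t:0<q_t<h\},\qquad d_t=q_t(h-q_t),\qquad d=\dim X=\sum_{t\in J/f}d_t>0,\]
where $J/f$ is the set of classes of $J$ modulo $f$.

Let $\omega_t$ be the determinant of the $\tau_t$-part of the Hodge bundle. A \emph{weight} is an $f$-periodic family of rational numbers $k=(k_t)_{t\in J}$. We usually record it by the sequence
\[ y_t=p^tk_t,\]
and write $[y]$ for the class of $\omega^k=\bigotimes_{t\in J\cap[1,f]}\omega_t^{k_t}$ in $\mathrm{Pic}\otimes\QQ$.

The affine symmetric group consists of the bijections $w$ of $\ZZ$ with $w(t+f)=w(t)+f$ and $\sum_{t=1}^f(w(t)-t)=0$. Let $W_q$ be the set of those which are increasing on each fibre of $q$. Put $wq=q\circ w^{-1}$, $wy=y\circ w^{-1}$ and
\[\mathcal C_w=\{y: wy\text{ is nondecreasing on }w(J)\}.\]

\begin{theorem}\label{A}
Let $w\in W_q$.
\begin{enumerate}
\item There is an isomorphism $\Phi_w$ between the perfections of $S_q$ and $S_{wq}$, outside closed subsets of codimension at least two, with $\Phi_w^*[wy]=[y]$. If all $k_t$ lie in $(p^{2f}-1)\ZZ[1/p]$, it induces an isomorphism
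\[H^0(S_q^\perf,\omega^k)\simeq H^0(S_{wq}^\perf,\omega^{k'}),\qquad k'_{w(t)}=p^{t-w(t)}k_t,\]
which commutes with the Hecke operators away from $p$.
\item Let $X_w$ be the component corresponding to $X$. The class $[wy]$ is nef on $X_w$ if and only if $y\in\mathcal C_w$, and it is then semiample.
\item The union of the sets $\mathcal C_w\smallsetminus\{0\}$ is the set of positive weights which are nondecreasing on each fibre of $q$. There are finitely many chambers $\mathcal C_w$ up to automorphisms of $X^\perf$ in codimension one.
\end{enumerate}
\end{theorem}

For $t\in J$, let $t^-$ and $t^+$ be the predecessor and the successor of $t$ in its fibre of $q$. There is an effective $\QQ$-divisor $D_t$ of class $p^{-t^-}[\omega_{t^-}]-p^{-t}[\omega_t]$. Up to a scalar, it is the divisor of a partial Hasse invariant or of one of its factors (Section \ref{s4}). To a weight we attach the convergent sums
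\[u_t=\sum_{s<t,\ q_s=q_t}y_s\qquad(t\in J).\]
Call $u$ \emph{convex} if $u_{t^-}+u_{t^+}\geq2u_t$ for all $t$. If $u\geq0$, let $u^\flat$ be its greatest convex minorant, and define the \emph{minimal weight} by
\[p^tk_t^\flat=y_t^\flat=u^\flat_{t^+}-u^\flat_t.\]

\begin{theorem}\label{B}
Some positive power of $\omega^k$ has a nonzero section on $X$ if and only if $u\geq0$. In that case every section of $\omega^{nk}$ vanishes along
\[ n\sum_{t\in J/f}(u_t-u_t^\flat)D_t.\]
If $u>0$ and $n$ is sufficiently divisible, this is exactly the fixed divisor.
\end{theorem}

\begin{theorem}\label{C}
Let $c$ be the degree of $X$ with respect to $\bigotimes_{t=1}^f\omega_t$. For an integral weight with $u\geq0$,
\[\dim H^0(X,\omega^{nk})=\frac{c\,n^d}{d!}\prod_{t\in J/f}(k_t^\flat)^{d_t}+o(n^d).\]
If $k>0$, the relative dimension of the subspace of forms which lift to characteristic zero tends to $\prod_{J/f}(k_t/k_t^\flat)^{d_t}$. This limit is $1$ if and only if $y$ is nondecreasing on each fibre of $q$.
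\end{theorem}

\begin{theorem}\label{D}
Let $r$ be the number of values of $q$ on $J$, where $a$ and $h-a$ count as one value in the inert case. The ring $R=\bigoplus_{k\in\ZZ^{J/f}}H^0(X,\omega^k)$ is finitely generated if and only if $r=1$.
\end{theorem}

\begin{example}
Take the split case with $f=2$ and $h=3$. If $(q_0,q_1)=(1,2)$, the chambers are the infinitely many cones $p^{2n-1}\leq k_0/k_1\leq p^{2n+1}$, and $k^\flat=k$ on the whole positive quadrant. If $(q_0,q_1)=(1,1)$, there is one chamber. For $k_0>pk_1>0$ the proportion of liftable forms is then $\bigl(4pk_0k_1/(k_0+pk_1)^2\bigr)^2$.
\end{example}

The nefness criterion in Theorem \ref{A}(2) is Yang's in the split case \cite{Y2}; we include a different and short proof, valid in both cases. The first sentence of Theorem \ref{B} is of the kind predicted in \cite{GK1}. We treat neither vector-valued weights nor noncompact varieties.

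\subsection{Construction}

Changing one component of a Dieudonn\'e module changes the signature. This device is due to Helm \cite{Hel}. It was developed in \cite{TX,XZ,vHS,Y2} into correspondences between special fibres, or between their strata. Our starting point is that the correspondence which exchanges two unequal neighbours $q_{t-1}$, $q_t$ is an isomorphism in codimension one. It is a Frobenius twist of the stratified Mukai flop between the two orders of a convolution in the affine Grassmannian, for which see \cite{CKL}. On weights it exchanges $y_{t-1}$ and $y_t$. Two equal neighbours cannot be exchanged. They give instead a Hasse divisor covered by rational curves, which forces divisibility as in \cite{DK}. So one divides until $y$ is nondecreasing on each fibre of $q$, and then sorts $y$ by flops.

Section \ref{s2} fixes notation. Section \ref{s3} constructs the flops and Section \ref{s4} the divisors $D_t$. Nefness is treated in Section \ref{s5} and semiampleness in Section \ref{s6}, by an induction modelled on that of Bhatt and Scholze \cite{BS}. The last three sections prove Theorems \ref{B}, \ref{C} and \ref{D}.

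\section{Notation and decompositions}\label{s2}

Fix a PEL datum $(B,*,\mathbb V,\langle\,,\rangle)$ of type A, unramified at $p$ as in \cite[\S5]{Kot}, and a sufficiently small level $K^p$. Here $B$ is simple with centre $L$, and $\dim_L\mathbb V=h[B:L]^{1/2}$. Kottwitz's moduli problem involves $\mathbb V$ only through $\mathbb V\otimes\mathbb A_f^p$ and the determinant condition. For any signature $q$, let $S_q$ be the moduli scheme over $\kappa$ with the determinant condition of $q$.

Thus, after Morita equivalence, the $\tau_t$-part $H_t$ of the de Rham homology of the universal abelian scheme $A$ has rank $h$, and its Hodge subbundle $E_t$ has rank $q_t$. We put $\omega_t=\det E_t$. The scheme $S_q$ is smooth, with tangent bundle $\bigoplus_{t=1}^f\Hom(E_t,H_t/E_t)$ by Kodaira--Spencer. The determinant of the Hodge bundle is ample on it \cite{MB}. For the signature in the theorems we assume:
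\begin{itemize}
\item[(P)] $\mathrm{End}_B\mathbb V$ is a division algebra, or $q_t\in\{0,h\}$ for some $t$.
\end{itemize}
Either condition excludes a toric part in a semistable degeneration. Then $S_q$ is projective, and is the special fibre of a smooth projective $W(\kappa)$-scheme. Condition (P) passes from $q$ to $wq$. If $f=1$, then $\omega_0$ is ample and the theorems are immediate, so we suppose $f\geq2$.

Let $C_t\subset H_t$ be the kernel of Verschiebung. It is horizontal for the Gauss--Manin connection, and
\[F:(H_{t-1}/E_{t-1})^{(p)}\xrightarrow{\sim}C_t,\qquad V:H_t/C_t\xrightarrow{\sim}E_{t-1}^{(p)}.\]
Hence $\mathrm{ch}_i(H_t)=p^i\mathrm{ch}_i(H_{t-1})$. As $H_{t+2f}=H_t$, the rational Chern classes of $H_t$ vanish. Likewise $(\det H_t)^{p^{2f}-1}$ is canonically trivial. In the inert case the polarization gives $E_{t+f}\simeq(H_t/E_t)^\vee$. So in both cases the rational classes $e_t=p^{-t}[\omega_t]$ satisfy
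\begin{equation}\label{basic}
e_{t+f}=p^{-f}e_t,\qquad c_1(E_t)+c_1(C_t)=p^t(e_t-e_{t-1}),\qquad [y]=\sum_{t\in J/f}y_te_t.
\end{equation}
We have $e_t=0$ for $t\notin J$. The class $\omega=\sum_{t=1}^fp^te_t$ is a positive multiple of the Hodge class, so it is ample.

The next argument is van der Geer's for the tautological ring \cite{vdG}.

\begin{lemma}\label{taut}
Let $I$ be a set of $f$ consecutive integers. Sending the tautological subbundles to the $E_t$ defines an injective ring homomorphism
\[\bigotimes_{t\in I}\CH^*(\mathrm{Gr}(q_t,h))_\QQ\longrightarrow\CH^*(X)_\QQ.\]
Moreover $[y]^d=c\prod_{J/f}k_t^{d_t}$, and $[y]\cdot\omega^{d-1}=\frac cd\sum_{J/f}d_tk_t$.
\end{lemma}

\begin{proof}
The relations of the Chow ring of the Grassmannian hold because $c(E_t)c(H_t/E_t)=1$. The source satisfies Poincar\'e duality, with top degree $d$, so every nonzero ideal contains its top degree. The kernel does not, since $\omega^d=c>0$. In degree $d$ only the multidegree $(d_t)$ survives. This gives the first formula, and the second follows by differentiation.
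\end{proof}

Let $Z_t\subset S_q$ be the locus where $V:E_t\to E_{t-1}^{(p)}$ does not have maximal rank. Equivalently, $E_t\cap C_t\neq0$ and $E_t+C_t\neq H_t$.

\begin{lemma}\label{degen}
If $t-1$ or $t$ is not in $J$, then $Z_t$ is empty. Otherwise it meets $X$ and has codimension $|q_t-q_{t-1}|+1$. If $q_t=q_{t-1}$, it is the divisor of $\det V$, of class $p^t(e_{t-1}-e_t)$.
\end{lemma}

\begin{proof}
The first assertion is clear from the ranks of $E_t$ and $C_t$. Since $V$ is horizontal, the derivative of $V|_{E_t}$ at a point, with values in $\Hom(\ker,\mathrm{coker})$, is the Kodaira--Spencer map followed by
\[\Hom(E_t,H_t/E_t)\longrightarrow\Hom\bigl(E_t\cap C_t,H_t/(E_t+C_t)\bigr).\]
It is surjective. So $V|_{E_t}$ is transverse to the rank stratification, which gives the codimension $m=|q_t-q_{t-1}|+1$ and the last assertion.

If $Z_t\cap X$ were empty, $V|_{E_t}$ would be injective or surjective at every point of $X$. Then $c_m(E_{t-1}^{(p)}-E_t)=0$ if $q_t\leq q_{t-1}$, and $c_m(E_t-E_{t-1}^{(p)})=0$ otherwise. In the tensor product of Lemma \ref{taut}, one component of this class is a nonzero multiple of $c_m$ of the tautological bundle of rank $\max(q_{t-1},q_t)$. That is nonzero, as $m\leq\max(q_{t-1},q_t)<h$.
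\end{proof}

\section{The case of a perfect base}\label{s3}

\subsection{Modifications}

Let $T$ be a perfect $\kappa$-scheme and $x\in S_q(T)$, for an arbitrary signature $q$. Let $M_t$ be the $\tau_t$-part of the covariant Dieudonn\'e module, after Morita equivalence. It is locally free of rank $h$ over $W(\mathcal O_T)$, and
\[H_t=M_t/pM_t,\qquad E_t=VM_{t+1}/pM_t,\qquad C_t=FM_{t-1}/pM_t.\]
Let $N\subset H_t$ be a subbundle, with preimage $\widetilde N\subset M_t$. We define a locally free module $M'_t$ in two situations:
\begin{enumerate}
\item[(a)] if $N\supset E_t+C_t$, put $M'_t=\widetilde N$;
\item[(b)] if $N\subset E_t\cap C_t$, put $M'_t=p^{-1}\widetilde N$.
\end{enumerate}
Replace $M_t$ by $M'_t$, replace the $\bar\tau_t$-part by the dual lattice, and keep the other parts. As $f\geq2$, the neighbours of the two modified lattices are unchanged. Conditions (a) and (b) then say that the result is stable under $F$ and $V$.

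Over a perfect ring, $p$-divisible groups are equivalent to Dieudonn\'e modules (Gabber, Lau \cite{Lau}). We obtain a $p$-power quasi-isogeny $A\to A'$. The abelian scheme $A'$ inherits the endomorphisms and the level structure. It inherits a prime-to-$p$ polarization because the new lattice is self-dual.

\begin{definition}
The resulting point $x'\in S_{q'}(T)$ is the \emph{modification of $x$ at $t$ along $N$}.
\end{definition}

The new Hodge bundles are $E'_t=VM_{t+1}/pM'_t$ and $E'^{(p)}_{t-1}\simeq M'_t/FM_{t-1}$. In case (a), $E'_t$ is an extension of $E_t$ by $H_t/N$, and $E'^{(p)}_{t-1}=N/C_t$. In case (b), $E'_t=E_t/N$, and $E'^{(p)}_{t-1}$ is an extension of $N$ by $E_{t-1}^{(p)}$. In both cases
\begin{equation}\label{change}
e'_t=e_t-p^{-t}c_1(N),\qquad e'_{t-1}=e_{t-1}+p^{-t}c_1(N),
\end{equation}
and nothing changes at the other indices modulo $f$.

\begin{lemma}\label{curve}
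Through every closed point $x\in Z_t$ passes a rational curve on which the degree of $[y]$ is a fixed positive multiple of $y_t-y_{t-1}$.
\end{lemma}

\begin{proof}
Modify $x$ along a line in $E_t\cap C_t$, obtaining $x'$. The subspace $E'_t+C'_t$ is strictly contained in the hyperplane $M_t/pM'_t$ of $H'_t$, because $E_t+C_t\neq H_t$. So this hyperplane belongs to a pencil of hyperplanes containing $E'_t+C'_t$. The pencil is a subbundle of degree $-1$ of the constant bundle $H'_t$ on $\mathbb P^1$. Modify the constant family $x'$ along it. This gives a map $\mathbb P^{1,\perf}\to S_q$ through $x$, on which $[y]$ has degree $p^{-t}(y_t-y_{t-1})$ by \eqref{change}.
\end{proof}

\subsection{Flops}

Let $s_t$ exchange $t-1+nf$ and $t+nf$ for all $n\in\ZZ$.

\begin{proposition}\label{flop}
If $q_{t-1}\neq q_t$, there is an isomorphism
\[\Phi_{s_t}:(S_q\smallsetminus Z_t)^\perf\xrightarrow{\sim}(S_{s_tq}\smallsetminus Z_t)^\perf\]
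with canonical isomorphisms $\Phi_{s_t}^*\omega_t\simeq\omega_{t-1}^p$ and $\Phi_{s_t}^*\omega_{t-1}^p\simeq\omega_t$.
\end{proposition}

\begin{proof}
By symmetry suppose $q_t<q_{t-1}$. Outside $Z_t$, the sum $N=E_t\oplus C_t$ is a subbundle of corank $q_{t-1}-q_t$. The modification along it has signature $s_tq$, and $M'_t=VM_{t+1}+FM_{t-1}$. Thus $E'_t+C'_t=H'_t$, so the new point is outside $Z_t$. Also $E'_t\cap C'_t=pM_t/pM'_t$, and the modification along this subbundle gives back $M_t$.

Conversely, start outside $Z_t$ in $S_{s_tq}$ and modify along the subbundle $E_t\cap C_t$. Then $pM'_t=VM_{t+1}\cap FM_{t-1}$, so $E'_t\cap C'_t=0$ and $E'_t+C'_t=M_t/pM'_t$. The first construction gives back $M_t$. So the two maps are inverse to each other.

In the first construction, $E'^{(p)}_{t-1}=N/C_t\simeq E_t$, and $E'_t$ is an extension of $E_t$ by $H_t/N\simeq E_{t-1}^{(p)}/VE_t$. Take determinants.
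\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(1) and (3)]
We use induction on the length of $w$. If $w\neq1$, choose $t$ with $w(t-1)>w(t)$. Then $q_{t-1}\neq q_t$, and $ws_t$ is shorter and lies in $W_{s_tq}$. Put $\Phi_w=\Phi_{ws_t}\circ\Phi_{s_t}$. By Lemma \ref{degen} and Proposition \ref{flop}, it is an isomorphism outside codimension two, and $\Phi_w^*e_{w(s)}=e_s$ for all $s$.

Sections extend across codimension two. For exponents divisible by $p^{2f}-1$, all our identifications of line bundles are functorial in the $p$-divisible group. The Hecke action changes only the level structure, so it commutes with them. This proves (1).

A nonzero $y\in\mathcal C_w$ is positive, since $y_{t+f}=p^fy_t$, and it is nondecreasing on the fibres of $q$. Conversely, let $y$ have these properties, and extend it by $y_t=p^t$ for $t\notin J$. Order the integers lexicographically by $(y_t,t)$. As $y_t$ tends to $0$ and to $\infty$ at the two ends, this ordered set is isomorphic to $\ZZ$, by a map $w$ unique up to an additive constant. Translation by $f$ preserves the order, moves every element up and has $f$ orbits, so $w(t+f)=w(t)+f$. The sum $\sum_{t=1}^f(w(t)-t)$ is divisible by $f$, and we choose the constant so that it vanishes. Then $w\in W_q$ and $y\in\mathcal C_w$.

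Finally, there are only finitely many varieties $X_w$. If $X_w=X_{w'}$, then $\Phi_{w'}^{-1}\Phi_w$ pulls $\mathcal C_{w'}$ back to $\mathcal C_w$.
\end{proof}

\begin{remark}\label{finite}
After composition with a power of Frobenius, an isomorphism $U^\perf\simeq U'^\perf$ comes from a finite universal homeomorphism $U\to U'^{(p^n)}$. Apply this to $\Phi_w$, and let $Y_w$ be the normalization of $X_w^{(p^n)}$ in the function field of $X$. It is a normal projective variety, isomorphic to $X$ outside codimension two, on which $p^n[y]$ is the pull-back of $[wy]$. Consequently $\Phi_w$ identifies the $\QQ$-divisors of $X$ and $X_w$, respecting supports, effectivity and $\QQ$-linear equivalence. Moreover $\vol_X[y]=\delta_w\vol_{X_w}[wy]$ for a constant $\delta_w>0$.
\end{remark}

The following maps play the role of partial Frobenius morphisms.

\begin{lemma}\label{frob}
Let $I\subsetneq\ZZ$ be a nonempty union of fibres of $q$, with $I+f=I$. There are an automorphism $\Phi$ of $X^\perf$ in codimension one and numbers $\alpha>1>\beta>0$ such that $\Phi^*e_t=\alpha e_t$ for $t\in I$ and $\Phi^*e_t=\beta e_t$ for $t\notin I$.
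\end{lemma}

\begin{proof}
Let $m=|I/f|$. Put $w(t)=t+2f(f-m)$ on $I$ and $w(t)=t-2fm$ elsewhere. Then $w\in W_q$, $wq=q$ and $\Phi_w^*e_t=p^{w(t)-t}e_t$. Take a power of $\Phi_w$ which preserves $X$.
\end{proof}

\section{Construction of the divisors $D_t$}\label{s4}

The bijection $t\mapsto t^-$ of $J$ commutes with translation by $f$. Put $\eta_t=e_{t^-}-e_t$. Since $y_t=u_{t^+}-u_t$, we have
\begin{equation}\label{uform}
[y]=\sum_{t\in J/f}u_t\eta_t.
\end{equation}
We construct an effective $\QQ$-divisor $D_t$ of class $\eta_t$ for one $t$ in each class modulo $f$, and put $D_{t+f}=p^{-f}D_t$.

Call $t$ \emph{isolated} if $t^-\equiv t\pmod f$. Then $t+f\ZZ$ is a union of fibres of $q$, and $\eta_t$ is a positive multiple of $[\omega_t]$. The partial Hasse invariant $\Ha_{\tau_t}$ of \cite[\S4]{Her} is a section of a positive power of $\omega_t$. It is invertible on the $\mu$-ordinary locus, which is dense \cite{Wed}. We take for $D_t$ the appropriate multiple of its divisor.

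Suppose $t$ is not isolated. If $t^-<t-1$, then $q_{t-1}\neq q_t$. The flop at $t$ moves $t$ down, and it does not move $t^-$ down. Repeating this, we find $w\in W_q$ with $w(t^-)=w(t)-1$. We put
\[D_t=p^{-w(t)}\Phi_w^*Z_{w(t)}.\]
By Lemma \ref{degen}, this divisor has class $\eta_t$ and is nonzero on $X$.

\begin{remark}
For $t$ not isolated, Theorem \ref{B} shows that $D_t$ is the only effective $\QQ$-divisor in its class, since $u^\flat=0$ for the weight $\eta_t$. So $D_t$ does not depend on $w$. It is proportional to the divisor of the corresponding factor of $\Ha_{\tau_t}$, described at the end of \cite[\S9]{Her}.
\end{remark}

\section{The nef cone}\label{s5}

Put $\nu_t=e_t+\dots+e_{t+f-1}$, so that $\nu_t-\nu_{t+1}=(1-p^{-f})e_t$. A nondecreasing weight extends to a nondecreasing sequence on $\ZZ$ with $y_{t+f}=p^fy_t$, and then
\begin{equation}\label{rays}
(1-p^{-f})[y]=\sum_{t=1}^f(y_t-y_{t-1})\nu_t.
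\end{equation}

\begin{proposition}\label{nef}
The class $[y]$ is nef on $X$ if and only if $y$ is nondecreasing on $J$. If $y$ is strictly increasing, $[y]$ is ample.
\end{proposition}

\begin{proof}
For sufficiency it is enough to show that $\nu_0$ is nef, by \eqref{rays} and because $\tau_0$ is arbitrary. Let $T$ be the perfection of a smooth complete curve and $x\in S_q(T)$. Consider all the families over $T$, of any signature, obtained from $x$ by successive modifications at indices $0<t<f$. By \eqref{change}, they all have the same $\deg\nu_0$. They all have $\deg\omega\geq0$. Given $\varepsilon>0$, choose one for which $\deg\omega$ is within $\varepsilon$ of the infimum.

A modification along $N$ lowers $\deg\omega$ by $(1-1/p)\deg N$. So every subbundle $N$ as in (a) or (b), at an index $0<t<f$, has degree at most $2\varepsilon$. Our bundles descend to a Frobenius twist of the curve. We may therefore apply this to the subbundle $N^-=E_t\cap C_t$ and to the saturation $N^+$ of $E_t+C_t$. By \eqref{basic},
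\[p^t\deg(e_t-e_{t-1})=\deg E_t+\deg C_t\leq\deg N^-+\deg N^+\leq4\varepsilon.\]
Hence $\deg e_t-4t\varepsilon$ is nonincreasing for $0\leq t<f$. Chebyshev's sum inequality gives
\[0\leq\deg\omega=\sum_{t=0}^{f-1}p^t\deg e_t\leq\frac{1+p+\dots+p^{f-1}}{f}\deg\nu_0+O(\varepsilon),\]
with a constant depending only on $p$ and $f$. So $\deg\nu_0\geq0$.

If $y$ is strictly increasing, then $[y]-\varepsilon\omega$ is nef for small $\varepsilon$, and $[y]$ is ample.

Necessity is clear if $|J/f|=1$. Otherwise let $s<t$ be consecutive in $J$. Move $t$ down to $s+1$ by flops across indices outside $J$. These flops are everywhere isomorphisms, by Lemma \ref{degen}. On the new variety, Lemmas \ref{degen} and \ref{curve} give a curve on which the degree of $[y]$ is a positive multiple of $y_t-y_s$.
\end{proof}

\section{Semiampleness}\label{s6}

The next proposition, with \eqref{rays} and Proposition \ref{nef}, completes the proof of Theorem \ref{A}.

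\begin{proposition}\label{semi}
For every signature satisfying \textup{(P)}, the class $\nu_0$ is semiample on $S_q$.
\end{proposition}

We use Keel's theorem \cite[Theorem 0.2]{Kee}: a nef line bundle on a projective scheme in characteristic $p$ is semiample if its restriction to its exceptional locus is. The exceptional locus is the closure of the union of the subvarieties of positive dimension on which the bundle is not big.

We work with perfections throughout this section. There, sections on two closed subschemes glue as soon as they agree on the reduced intersection. Also a proper surjection with connected fibres induces an isomorphism on the sections of any line bundle.

\subsection{A stratification}

For $x\in S_q(T)$ put $Q=M_f/F^fM_0$. The submodules $Q_t=F^{f-t}M_t/F^fM_0$, for $0\leq t\leq f$, form a \emph{filtration of type $q$}: each quotient $Q_{t+1}/Q_t\simeq E_t^{(p^{f-t})}$ is a vector bundle of rank $q_t$ on $T$. Conversely, a filtration of $Q$ of any type $q'$ defines locally free lattices $M'_t$, for $0<t<f$, with $pM'_{t+1}\subset FM'_t\subset M'_{t+1}$. As in Section \ref{s3}, it defines a point of $S_{q'}(T)$ with the same $Q$.

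By \cite[\S5]{BS}, $Q$ has a functorial determinant line bundle $\mathcal N$. For every such filtration, $\mathcal N$ is the product of the determinants of the graded pieces. Its class is therefore $p^f\nu_0$.

At a closed point $x$, let $\rho(x)$ be the partition with parts $\dim p^iQ/p^{i+1}Q$, for $0\leq i<f$. We order partitions by dominance. The set $\{\rho(x)\geq\rho\}$ is closed, by semicontinuity of the length of $Q/p^iQ$. Let $q^\downarrow$ be the decreasing rearrangement of $(q_0,\dots,q_{f-1})$.

\begin{lemma}\label{fibres}
The filtrations of $Q$ of type $q'$ are parametrized by the perfection of a projective $S_q$-scheme. Its fibre at $x$ is nonempty if and only if $\rho(x)\geq q'^\downarrow$, and it is then connected.
\end{lemma}

\begin{proof}
Choosing $Q_{f-1},Q_{f-2},\dots$ in turn exhibits the space as a closed subscheme of a tower of Grassmann bundles. Write $Q_x=\bigoplus W(\kappa)/p^{a_j}$. The submodules with quotient $\kappa^m$ have exactly the types obtained by lowering $m$ of the $a_j$ by one. So a filtration exists if and only if there is a $0$--$1$ matrix with row sums $a_j$ and column sums $q'_t$. By the Gale--Ryser theorem, this means $\rho(x)\geq q'^\downarrow$.

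The possible $Q_{f-1}$ form a closed subset of a Grassmannian of $Q_x/pQ_x$. It is stable under the image of $\mathrm{Aut}(Q_x)$, which is a parabolic subgroup. So it is a union of Schubert varieties and is connected. The fibres over it are connected, by induction on the number of steps.
\end{proof}

Let $\partial S_q$ be the closed subset where $\rho(x)>q^\downarrow$.

\begin{lemma}\label{exc}
The exceptional locus of $\nu_0$ is contained in $\partial S_q$.
\end{lemma}

\begin{proof}
Put $I=\{0,\dots,f-1\}$. At a point of $Z_t$, with $0<t<f$, we can modify along a hyperplane or along a line. This produces filtrations of $Q$ in which $(q_{t-1},q_t)$ is replaced by $(q_{t-1}\mp1,q_t\pm1)$. One of the two types strictly dominates $q^\downarrow$. So $Z_t\subset\partial S_q$.

The flops at $0<t<f$ preserve $Q$. Hence, for $w\in W_q$ preserving $I$, the map $\Phi_w$ is an isomorphism from $S_q\smallsetminus\partial S_q$ onto $S_{wq}\smallsetminus\partial S_{wq}$. If $t^-$ and $t$ lie in $I\cap J$, the construction of Section \ref{s4} uses only such flops. It gives an effective divisor of class $\eta_t$ supported in $\partial S_q$.

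For small rational $\varepsilon>0$, write $\nu_0-\varepsilon\omega=\sum_Iz_te_t$ with $z_t=1-\varepsilon p^t$. Choose distinct rational numbers $z'_t\in[\frac34,\frac54]$, for $t\in I$, which on each fibre of $q|_I$ are increasing and have the same sum as the $z_t$. On each fibre, $z-z'$ is decreasing with sum zero, so its partial sums are nonnegative. By Abel summation, $\sum_I(z_t-z'_t)e_t$ is a nonnegative combination of the classes $\eta_t$ just considered. If $w$ sorts the $z'_t$, then $\sum_Iz'_te_t$ is the pull-back by $\Phi_w$ of an ample class, by Proposition \ref{nef}.

So for every $x\notin\partial S_q$, the class $\nu_0-\varepsilon\omega$ has an effective representative avoiding $x$. It follows that $\nu_0$ is big on every subvariety through $x$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Proposition \ref{semi}]
We use descending induction on $q^\downarrow$; the case of dimension zero is trivial. Let $\rho>q^\downarrow$ be a partition with $f$ parts in $\{0,\dots,h\}$, viewed as a signature. It satisfies (P), since a part $0$ or $h$ of $q^\downarrow$ persists in $\rho$.

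By induction, $\mathcal N$ is semiample on $S_\rho$. Let $g$ be the associated morphism with connected fibres, so that a power of $\mathcal N$ is the pull-back of an ample bundle. By Lemma \ref{exc}, the fibres of positive dimension lie in $\partial S_\rho$. So $\partial S_\rho$ is a union of fibres of $g$. Serre's theorems on the target of $g$ now give two facts.
\begin{enumerate}
\item[(i)] For $x\notin\partial S_\rho$, some power of $\mathcal N$ has a section vanishing on $\partial S_\rho$ and not at $x$.
\item[(ii)] Every section on $\partial S_\rho$ of a positive power of $\mathcal N$ has a power which extends to $S_\rho$.
\end{enumerate}

Let $\Sigma_\rho\subset S_q$ be the locus $\rho(x)\geq\rho$, and $\partial\Sigma_\rho$ the locus $\rho(x)>\rho$. Let $T_\rho$ parametrize the points of $S_q$ with a second filtration of $Q$, of type $\rho$. It equally parametrizes the points of $S_\rho$ with a second filtration of type $q$. By Lemma \ref{fibres}, both maps
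\[\Sigma_\rho\longleftarrow T_\rho\longrightarrow S_\rho\]
are proper and surjective with connected fibres. They preserve $Q$, hence $\mathcal N$ and the boundaries. So (i) and (ii) hold for the pair $(\Sigma_\rho,\partial\Sigma_\rho)$.

Suppose $\mathcal N$ is semiample on a closed union of strata $\Sigma\subsetneq\partial S_q$, possibly empty. Let $\rho$ be maximal among the types occurring in $\partial S_q\smallsetminus\Sigma$. Then $\Sigma\cap\Sigma_\rho=\partial\Sigma_\rho$. By (ii), powers of the sections on $\Sigma$ extend to $\Sigma\cup\Sigma_\rho$. The sections in (i) extend by zero. So $\mathcal N$ is semiample on $\Sigma\cup\Sigma_\rho$. After finitely many steps it is semiample on $\partial S_q$. We conclude by Lemma \ref{exc} and Keel's theorem.
\end{proof}

\section{Multiplicity of the divisors $D_t$}

A sequence $u$ is convex exactly when the corresponding weight $y$ is nondecreasing on each fibre of $q$. Then $y\geq0$ and $u\geq0$, because both tend to $0$ at $-\infty$.

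\begin{lemma}\label{hull}
Let $u\geq0$. Then $y^\flat$ is a weight, and it is zero on each fibre on which $u$ has a zero. If $u>0$, then $y^\flat$ is positive and lies in a chamber $\mathcal C_w$. Moreover $u^\flat$ is then obtained, on each fibre, by linear interpolation between the points where $u^\flat=u$.
\end{lemma}

\begin{proof}
We have $u^\flat\geq0$, and $u^\flat_{t+f}=p^fu^\flat_t$ by uniqueness. If $u$ has a zero on a fibre, the zeros are unbounded in both directions, and convexity gives $u^\flat=0$ there.

On any other fibre, $u$ is bounded below by a small positive multiple of the convex sequence attached to $\omega$. So $u^\flat>0$ there, and $y^\flat>0$ by monotonicity and periodicity. The sequence $u^\flat$ is not affine, so it has a periodic set of corners. At a corner $u^\flat=u$, since otherwise we could raise that one value. This gives the interpolation and the rationality of $y^\flat$. The chamber is provided by Theorem \ref{A}(3).
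\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
If $u\geq0$, then $\sum u_tD_t$ is effective of class $[y]$, by \eqref{uform}.

Conversely, let $D$ be an effective $\QQ$-divisor on $X$ of class $[y]$. For each class $t\in J/f$ which is not isolated, in turn, subtract the largest multiple $b_tD_t$ that leaves an effective divisor. Put $b_t=0$ for isolated $t$. The remainder $D'$ has a weight $y'$, with $u'=u-b$. We claim that $y'_{t^-}\leq y'_t$ for all $t\in J$.

Suppose $t$ is not isolated. Some component of $D_t$ is not in the support of $D'$. So on the variety $X_w$ of Section \ref{s4}, there is a point of $Z_{w(t)}$ outside the transform of $D'$. The curve of Lemma \ref{curve} through that point has nonnegative intersection with the transform. This says that $y'_t-y'_{t^-}\geq0$.

Suppose $t$ is isolated, and apply Lemma \ref{frob} to $I=t+f\ZZ$. The divisors $(\Phi^n)^*D'$ are effective. Intersecting them with $\omega^{d-1}$ gives, by Lemma \ref{taut},
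\[\alpha^nd_t\,p^{-t}y'_t+\beta^n\sum_{s\in J/f,\ s\neq t}d_s\,p^{-s}y'_s\geq0.\]
Letting $n\to\infty$, we get $y'_t\geq0$. As $y'_{t^-}=p^{t^--t}y'_t$, the claim follows.

So $u'$ is convex and $0\leq u'\leq u$. Therefore $u'\leq u^\flat$, that is, $b\geq u-u^\flat$. This proves the first two assertions.

If $u>0$, the class $[wy^\flat]$ is semiample on some $X_w$, by Lemma \ref{hull} and Theorem \ref{A}(2). By Remark \ref{finite}, the sufficiently divisible multiples of $[y^\flat]$ have no fixed divisor on $X$.
\end{proof}

\section{Dimensions and compatibility with lifting}

\begin{proof}[Proof of Theorem \ref{C}]
Consider one flop, so that $\vol[y]=\delta\vol[s_ty]$ by Remark \ref{finite}. By Lemma \ref{taut}, the polynomials $[y]^d$ and $\delta[s_ty]^d$ are multiples of the same monomial. Take a positive nondecreasing sequence on $\ZZ$ with $y_{s+f}=p^fy_s$ and $y_{t-1}=y_t$. It gives a class which is nef on both sides of the flop, so both polynomials compute its volume. Hence they are equal.

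It follows that the ratio $\vol[y]/[y]^d$, for $y>0$, is invariant under flops. It is therefore $1$ on every chamber. If $u>0$, Theorem \ref{B} and Lemma \ref{hull} give
\[\vol[y]=\vol[y^\flat]=[y^\flat]^d=c\prod_{J/f}(k_t^\flat)^{d_t}.\]
If $u\geq0$ has a zero, then $[y]-\varepsilon\omega$ is effective for no $\varepsilon>0$. So $[y]$ is not big, and both ends of this formula vanish. The volume of a big line bundle is a limit \cite{LM}, which gives the first assertion.

Let $k>0$, and let $\mathcal X/W(\kappa)$ be the lift of $X$ given by the moduli problem. Over $\mathbb C$, the curvature of $\omega_t$ is the invariant K\"ahler form of the corresponding factor of the symmetric domain. So $\omega^k$ is ample on the generic fibre. The image of $H^0(\mathcal X,\omega^{nk})$ in $H^0(X,\omega^{nk})$ thus has dimension $[y]^dn^d/d!+o(n^d)$, and we obtain the stated limit.

By Lemma \ref{hull}, $y^\flat$ is obtained by replacing $y$ by its average on blocks of consecutive elements of each fibre. The exponent $d_t$ is constant on a block. By the inequality between arithmetic and geometric means, the limit is less than $1$ unless $y=y^\flat$.
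\end{proof}

\section{Finite generation}

\begin{proof}[Proof of Theorem \ref{D}]
Suppose $r\geq2$. Choose $s\in J$, and apply Lemma \ref{frob} to $I=q^{-1}\{q_s,q_{s+f}\}$, which meets $J$ without containing it. Put $A_n=(\Phi^n)^*\omega$. After perfection, the rational map from $X$ to $\operatorname{Proj}\bigoplus_mH^0(X,mA_n)$ is $\Phi^n$.

Assume that $R$ is finitely generated. The target of this map is the quotient, by the grading torus, of the semistable locus in $\operatorname{Spec}R$ for the character $A_n$. A point is semistable when $A_n$ lies in the cone spanned by the degrees of the generators which do not vanish there. So there are finitely many possible semistable loci, and finitely many such rational maps. Hence some $\Phi^m$, with $m>0$, extends to an automorphism of $X^\perf$. Then $A_{jm}$ is ample for all $j$. But its weight is not monotone for large $j$, which contradicts Proposition \ref{nef}.

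Suppose $r=1$. Then every class of $J$ modulo $f$ meets every fibre of $q|_J$. For a nonempty $f$-periodic set $P\subset J$, consider the $u\geq0$ whose linear interpolation between the points of $P$ is convex and at most $u$. They form a rational polyhedral cone, on which $u^\flat$ is that interpolation. These finitely many closed cones cover the set $u>0$, by Lemma \ref{hull}, hence the set $u\geq0$.

A positive weight which is nondecreasing on the fibres satisfies $k_s\leq p^{2f}k_t$ for all $s,t\in J$. So $y_s<y_t$ whenever $t-s>2f$, and only finitely many chambers occur. We can therefore cover the cone $u\geq0$ by finitely many rational polyhedral cones $\Gamma$, on each of which $y\mapsto y^\flat$ is linear with values in a single $\mathcal C_w$.

Let $N$ be sufficiently divisible. By Theorem \ref{B} and Remark \ref{finite},
\[\bigoplus_{k\in\Gamma\cap N\ZZ^{J/f}}H^0(X,\omega^k)\simeq\bigoplus_{k\in\Gamma\cap N\ZZ^{J/f}}H^0(Y_w,\mathcal L_k),\]
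where $\mathcal L_k$ depends additively on $k$ and has class $[y^\flat]$. These line bundles are semiample by Theorem \ref{A}(2). The multigraded section ring of finitely many semiample line bundles on a projective variety is finitely generated (Zariski; see \cite[Lemma 2.8]{HK}). So the ring above is finitely generated for each $\Gamma$. Hence so is the subring of $R$ graded by $N\ZZ^{J/f}$. Finally, $R$ is integral over this subring and lies in a finite extension of its fraction field, so it is finite over it.
\end{proof}

\begin{remark}
The scalar weights form a face of the monoid of dominant weights, so their forms are a quotient of the ring of all vector-valued automorphic forms on $X$. That ring is therefore not finitely generated either when $r\geq2$.
\end{remark}

\end{document}
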